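\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Spectral reciprocity and the least non-vanishing twist]{Spectral reciprocity and the least non-vanishing Dirichlet twist on $\GL(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a cuspidal automorphic representation of $\PGL(4)$ over $\mathbb Q$ of level one. We prove a reciprocity formula for a first moment of the central values $L(1/2,\Pi\times\chi)$, weighted by Gauss sums, and deduce square-root cancellation in this moment. If $\Pi_\infty$ has no constituent of weight $2$, we also find a non-vanishing twist whose conductor is polynomial in the analytic conductor of $\Pi$.
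\end{abstract}
\maketitle

\section{Introduction}

One of the main uses of spectral reciprocity is to show that central $L$-values do not vanish. Blomer, Li and Miller \cite{BLM} applied it to $\GL(4)\times\GL(2)$. Nunes \cite{N} gave a version, in terms of periods, of the formula of Blomer and Khan \cite{BK}, and deduced a simultaneous non-vanishing result for $\GL(3)\times\GL(2)$ and $\GL(2)$. In both applications an $L$-function of degree $4$ and level one is twisted by a family of forms on $\GL(2)$.

The problem is considerably harder if one may only twist by Dirichlet characters. There are about $Q^2$ characters of conductor at most $Q$, and in degree $4$ the approximate functional equation also has about $Q^2$ terms. The large sieve therefore just fails to give anything. Luo \cite{Luo} proved the existence of non-vanishing central twists for $\GL(3)$. Radziwi\l\l{} and Yang \cite{RY} reached $\GL(4)$ by evaluating a first moment over specially chosen moduli, saving a power of $\log Q$. Recently Li, Li and Lin \cite{LLL} saved a power of $Q$ for a product of $L$-functions of degrees $3$ and $1$, and they point out that a power saving for $\GL(4)$ is open.

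Radziwi\l\l{} and Yang remark that their argument can be made to give some explicit bound for the least conductor of a non-vanishing twist. With a logarithmic saving, one does not expect this bound to be polynomial in the analytic conductor $C(\Pi)$.

In this article we work in level one. We obtain a polynomial bound, as well as a power saving in a weighted first moment over all moduli. To our knowledge, neither was previously available for cusp forms on $\GL(4)$.

\subsection{Statement of results}

Throughout, $\Pi$ is a cuspidal automorphic representation of $\PGL(4)$ over $\mathbb Q$ which is unramified at every finite place. The representation $\Pi_\infty$ is an isobaric sum of characters and of twists of discrete series of $\GL_2(\mathbb R)$. We say that it \emph{has no constituent of weight $2$} if the discrete series of weight $2$ is not among these. This holds for every Hecke--Maass cusp form on $\mathrm{SL}_4(\mathbb Z)$.

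\begin{thm}\label{least}
There is an absolute constant $A$ with the following property. Suppose that $\Pi_\infty$ has no constituent of weight $2$, and let $\delta\in\{0,1\}$. Then there is a primitive Dirichlet character $\chi$ with $\chi(-1)=(-1)^\delta$ such that
$$
\operatorname{cond}(\chi)\le C(\Pi)^A\qquad\text{and}\qquad |L(\tfrac12,\Pi\times\chi)|\ge C(\Pi)^{-A}.
$$
\end{thm}

\begin{cor}\label{cor}
Let $\pi_1\ne\pi_2$ be generated by holomorphic or Maass Hecke cusp forms for $\mathrm{SL}_2(\mathbb Z)$, with weights or spectral parameters at most $T$. Each of $L(\frac12,\operatorname{Sym}^3\pi_1\times\chi)$ and $L(\frac12,\pi_1\times\pi_2\times\chi)$ is non-zero for some $\chi$ of prescribed parity and of conductor $T^{O(1)}$.
\end{cor}

We now describe the moment behind Theorem \ref{least}. For $c\ge1$ and $(a,c)=1$, put
\begin{equation}\label{S}
\mc S(c;a):=\sum_{qr=c}\ \sideset{}{^*}\sum_{\substack{\chi\bmod q\\ \chi(-1)=(-1)^\delta}}\chi(a)\frac{\tau(\ol\chi)^2}{\varphi(q)}\,P(\tfrac12;r,\chi)\,L(\tfrac12,\Pi\times\chi).
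\end{equation}
The star restricts to primitive characters, and $\tau$ is the Gauss sum. The factor $P$, given explicitly in Section \ref{local}, accounts for the characters that are imprimitive modulo $c$, and it equals $1$ when $r=1$. The factor $\tau(\ol\chi)^2/q$ is a square root of the inverse root number, up to a constant. Thus \eqref{S} is a first moment of the central values of the Hardy functions attached to the twists.

\begin{thm}\label{moment}
The series
$$
Z(u):=\sum_{c\ge1}\frac{\mc S(c;1)}{c^{1+2u}}\qquad(\Ree u>2)
$$
extends holomorphically to $\Ree u>0$ by means of the reciprocity formula \eqref{rec1}. For every $W\in C_c^\infty(0,\infty)$ and $Q\ge1$ we have
\begin{equation}\label{sqrt}
\sum_{c\ge1}\mc S(c;1)\,W(c/Q)\ll_{W,\epsilon}C(\Pi)^{O(1)}Q^{1+\epsilon}.
\end{equation}
Moreover, for real $t\neq0$, the limit of $\sigma Z(\sigma+it)$ as $\sigma\to0^+$ is
$$
\frac{\Gamma(2it)\cosh(\pi t)}{(2\pi)^{2it}}\sum_{\pi}\frac{L(\frac12+it,\Pi\times\pi)+\gamma(\frac12)L(\frac12+it,\wt\Pi\times\pi)}{L(1,\operatorname{Ad},\pi)}.
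$$
Here $\pi$ runs over the Hecke--Maass cusp forms for $\mathrm{SL}_2(\mathbb Z)$ of spectral parameter $|t|$ and parity $(-1)^\delta$, and $\gamma$ is as in \eqref{FE}.
\end{thm}

The sum in \eqref{sqrt} involves about $Q^2$ central values, so this is square-root cancellation. There is no average over the critical line, and no hypothesis on $\Pi_\infty$.

Our basic tools are the balanced Voronoi formula and the Kuznetsov formula, which were first combined in \cite{BLM}. There the twists $L(s,\Pi\times\chi)$ are integrated along a vertical line, whereas we keep $s=1/2$ fixed. The price is a test function that behaves like a pure power at the origin, and this creates poles in $u$. Poles of a similar kind are familiar from Eisenstein series twisted by modular symbols \cite{Pe}.

The moment in Theorem \ref{moment} has no main term, so non-vanishing must come from another source. We continue a variant of $Z(u)$ across the line $\Ree u=0$. It has a pole at $u=-1/2$, produced by the elliptic curve of conductor $27$, whose residue is governed by an $L$-value at the edge of the critical strip. If all the twists of small conductor were very small, then the series would be small for $\Ree u$ large. By the three-circles theorem the residue would be small too, and it is not. The idea of reaching the centre from a value that is known not to vanish also underlies the $p$-adic method for cohomological representations \cite{DJR}.

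Our results have the following limitations. We do not obtain a power saving for the first moment without Gauss sums, and we have nothing to say about $\GL(n)$ for $n\ge5$. The qualitative theorem of \cite{RY} holds for every level and every $\Pi_\infty$, while Theorem \ref{least} does not. A constituent of weight $2$ can force our residue to vanish. A large level would crowd the line $\Ree u=0$ with poles, and our argument would no longer give a polynomial bound.

\subsection*{Plan of the paper}
Section \ref{notations} fixes the notation, and Section \ref{prelim} collects the results that we quote. Section \ref{local} contains the local computations leading to the Voronoi formula. The reciprocity formulae are proved in Section \ref{expansion} and continued past $\Ree u=0$ in Section \ref{continuation}. The theorems and the corollary are deduced in Section \ref{conclusion}.

\section{Notations}\label{notations}

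We fix $\delta\in\{0,1\}$ and write $\psi_\delta$ for the primitive character of conductor dividing $3$ with $\psi_\delta(-1)=(-1)^\delta$. With $S(n,b;c)$ the Kloosterman sum, we put
$$
S_\delta(n,b;c):=\tfrac12\big(S(n,b;c)+(-1)^\delta S(-n,b;c)\big).
$$
A bar over an integer denotes its inverse modulo the relevant modulus. As usual $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$. Our $L$-functions do not include archimedean factors.

Implied constants never depend on $\Pi$. We abbreviate $C=C(\Pi)$, and we write $X\preccurlyeq Y$ for $X\ll C^{O(1)}Y$. The exponent may depend on a fixed vertical strip, but only finitely many strips are used.

\section{Preliminaries on automorphic representations}\label{prelim}

\subsection{The representation $\Pi$ and its twists}

The constituents of $\Pi_\infty$ are of the form $\operatorname{sgn}^\beta|\cdot|^\nu$ or $D_k|\cdot|^\nu$, with $D_k$ the discrete series of weight $k\ge2$. By \cite{LRS,MS} we have $|\Ree\nu|\le\frac12-\frac1{17}$. Hence
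$$
L(s,\Pi_\infty\times\operatorname{sgn}^\delta)=\prod_{j=1}^4\Gamma_{\mathbb R}(s+\mu_j),\qquad \Ree\mu_j\ge-\tfrac12+\tfrac1{17}.
$$
We define $C(\Pi)=\prod_j(2+|\mu_j|)$, using the parameters for $\delta=0$.

If $\chi$ is primitive modulo $q$ and $\chi(-1)=(-1)^\delta$, then $L(s,\Pi\times\chi)$ is entire and
\begin{equation}\label{FE}
L(s,\Pi\times\chi)=\frac{\tau(\chi)^4}{q^{4s}}\gamma(s)L(1-s,\wt\Pi\times\ol\chi),\qquad \gamma(s):=\omega\prod_{j=1}^4\frac{\Gamma_{\mathbb R}(1-s+\ol{\mu_j})}{\Gamma_{\mathbb R}(s+\mu_j)}.
\end{equation}
The constant $\omega$ depends only on $\Pi_\infty$ and $\delta$, and $|\omega|=|\gamma(\frac12)|=1$.

Let $A(n,m)$ be the multiplicative function for which $A(p^k,p^b)$ is the Schur polynomial $s_{(k+b,b,0,0)}$ in the Satake parameters of $\Pi_p$. We define $\wt A(n,m)$ in the same way from $\wt\Pi$. The Satake parameters have product $1$ and modulus at most $p^{1/2}$, so
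\begin{equation}\label{trivial}
A(n,m)\ll nm^2.
\end{equation}
At every prime where a representation $\pi$ of $\PGL(2)$ is unramified, Cauchy's identity shows that $\sum A(n,m)\lambda_\pi(n)(nm^2)^{-s}$ has the same Euler factor as $L(s,\Pi\times\pi)$.

Let $f(z)=\eta(3z)^2\eta(9z)^2$, with $\eta$ the Dedekind function. This newform spans $S_2(\Gamma_0(27))$, and its Euler factor at $3$ is trivial. On the other hand $S_2(\Gamma_0(3))=0$.

\begin{lem}\label{edge}
If $\Pi_\infty$ has no constituent of weight $2$, then $|L(0,\Pi\times f)|\gg C^{-O(1)}$. The same holds for $\wt\Pi$.
\end{lem}

\begin{proof}
A constituent $\operatorname{sgn}^\beta|\cdot|^\nu$ contributes $\Gamma_{\mathbb C}(s+\nu+\frac12)$ to the archimedean factor of $L(s,\Pi\times f)$. A constituent $D_k|\cdot|^\nu$ contributes $\Gamma_{\mathbb C}(s+\nu+\frac k2)\Gamma_{\mathbb C}(s+\nu+\frac k2-1)$. Since $k\ge3$, the archimedean factor is $\prod_{j\le4}\Gamma_{\mathbb C}(s+\nu_j)$ with $\Ree\nu_j\ge\frac1{17}$. The functional equation gives
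$$
|L(0,\Pi\times f)|=27^2\prod_{j=1}^4\frac{|\nu_j|}{2\pi}\cdot|L(1,\wt\Pi\times f)|.
$$
By a theorem of Brumley \cite{Br}, the Rankin--Selberg $L$-function of two unitary cuspidal representations is bounded from below at $s=1$ by a negative power of their analytic conductors, with constants depending only on the degrees. This proves the claim for $\Pi$, and $\wt\Pi$ satisfies the same hypothesis.
\end{proof}

\subsection{The Kuznetsov formula}

We need the formula for $\Gamma_0(M)$ at the cusps $\infty$ and $0$, with one of the two indices equal to $b$, in the three cases
$$
(M,b)\in\{(1,1),\ (3,81),\ (27,1)\}.
$$
We put $\kappa=\sqrt{b/M}$.

Let $\varpi$ run through an orthonormal basis of the spectrum of $\Gamma_0(M)$. It consists of Maass cusp forms, holomorphic cusp forms of all even weights $k\ge2$, and finitely many families of Eisenstein series. We choose it so that each $\varpi$ lies in a single automorphic representation $\pi=\pi_\varpi$.

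A non-holomorphic $\varpi$ has a parity $\epsilon_\varpi=\pm1$ and a spectral parameter $t$. By \cite{Kim} we have $|\Ima t|\le7/64$, and $t$ is real when $M=1$. We put $\|\varpi\|=1+|t|$ or $\|\varpi\|=k$, as the case may be. We write $\int d\varpi$ for summation over the cusp forms together with integration over the Eisenstein series. Finally, set
$$
\mc J_\varpi(x):=\frac{\pi i}{2\sinh\pi t}\big(J_{2it}(4\pi x)-J_{-2it}(4\pi x)\big)+2(-1)^\delta\epsilon_\varpi\cosh(\pi t)K_{2it}(4\pi x)
$$
in the non-holomorphic case, and $\mc J_\varpi(x):=\pi i^kJ_{k-1}(4\pi x)$ in the holomorphic case.

Let $n\geq 1$, and let $\phi$ be smooth on $(0,\infty)$ with $x^j\phi^{(j)}(x)\ll\min(x^4,x^{-4})$ for $j\le3$. We add the Kuznetsov formulae for the two signs (see \cite[Theorem 1]{DI}, \cite[Chapter 9]{Iw} and, for the Kloosterman sums at these cusps, \cite{KY}). This gives
\begin{equation}\label{Kuz}
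\sum_{(c,M)=1}\frac{S_\delta(\ol Mn,b;c)}{c}\,\phi\Big(\frac{\kappa\sqrt n}{c}\Big)=\int w_\varpi(n)\int_0^\infty\mc J_\varpi(x)\phi(x)\frac{dx}x\,d\varpi .
\end{equation}
Here $w_\varpi(n)$ is a normalized product of the $n$-th Fourier coefficient of $\varpi$ at $\infty$ and the conjugate of its $b$-th coefficient at $0$. We shall use the following standard properties.

\begin{itemize}
\item[(K1)] We have $w_\varpi(n)=\sum_{d\mid (M,n)}\xi_{\varpi,d}\lambda_\pi(n/d)$ with $\xi_{\varpi,d}\ll\|\varpi\|^{O(1)}$. The set $\|\varpi\|\le T$ has measure $O(T^2)$.
\item[(K2)] In an Eisenstein family we have $\pi=\psi|\cdot|^{it}\boxplus\psi|\cdot|^{-it}$, with $\psi\in\{\psi_0,\psi_1\}$ and $\epsilon_\varpi=\psi(-1)$. The $\xi_{\varpi,d}$ are meromorphic functions of $t\in\mathbb C$ without real poles (see \cite{Y}).
\item[(K3)] For a Maass cusp form and $M=1$, we have $w_\varpi(n)=\lambda_\pi(n)/L(1,\operatorname{Ad},\pi)$. For $M=27$ and $\varpi$ proportional to $f$, we have $w_\varpi(n)=\xi\lambda_f(n)$ with an absolute constant $\xi\ne0$, because $f$ is an Atkin--Lehner eigenform.
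\end{itemize}

\begin{lem}\label{Lvarpi}
The series
$$
\mc L_\varpi(s,\Pi):=\sum_{n\ge1}\sum_{(m,M)=1}\frac{A(n,m)w_\varpi(n)}{(nm^2)^s}\qquad(\Ree s\ge3)
$$
equals $L(s,\Pi\times\pi)\sum_{d\mid M}\xi_{\varpi,d}R_d(3^{-s})$. Each $R_d$ is a polynomial of bounded degree, whose coefficients are fixed polynomials in the local parameters of $\Pi$ and $\pi$ at $3$. In particular $\mc L_\varpi(s,\Pi)$ is entire, and it is $\preccurlyeq(\|\varpi\|+|s|)^{O(1)}$ in fixed vertical strips. For $\varpi$ proportional to $f$ it equals $\xi L(s,\Pi\times f)$.
\end{lem}

\begin{proof}
By (K1) and Cauchy's identity, only the prime $3$ needs attention, and only when $M>1$. From a bounded index on, the sequence $k\mapsto A(3^k,1)\lambda_\pi(3^k/d)$ satisfies the linear recurrence whose characteristic roots are the products of the local parameters of $\Pi$ and $\pi$. Its generating series is therefore a polynomial times the Euler factor of $L(s,\Pi\times\pi)$ at $3$. The bound is the convexity bound. The last assertion follows from (K3).
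\end{proof}

\section{Local computations}\label{local}

For $(a,c)=1$ and $\Ree s>2$, define
$$
D(s;a,c):=\sum_{m\mid c}m^{1-2s}\sum_{n\ge1}\frac{A(n,m)S_\delta(an,1;c/m)}{n^s},
$$
and define $\wt D$ in the same way from $\wt A$. The functional equation below is the balanced Voronoi formula of \cite{BLM} and \cite{MZ}. We include a proof because we also need the decomposition into characters.

\begin{prop}\label{voronoi}
The function $D(s;a,c)$ is entire, of polynomial growth in vertical strips, and
\begin{equation}\label{vor}
D(s;a,c)=\gamma(s)\,c^{2-4s}\,\wt D(1-s;\ol a,c).
\end{equation}
We have $D(\frac12;a,c)=\mc S(c;a)$. There is an absolute constant $A_1>0$ such that
\begin{equation}\label{SbyL}
|\mc S(c;a)|\le c^{A_1}\max_\chi|L(\tfrac12,\Pi\times\chi)|,
\end{equation}
where $\chi$ runs over the characters occurring in \eqref{S}.
\end{prop}

\begin{proof}
We expand $a\mapsto S(an,1;c')$ into characters modulo $c'$. Consider the character induced by a primitive $\chi$ modulo $q$, and write $c'=qh$. Its coefficient is $\varphi(c')^{-1}$ times the product of the Gauss sums of $\ol\chi$ modulo $c'$ at the frequencies $1$ and $n$.

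The first of these Gauss sums is $\mu(h)\ol\chi(h)\tau(\ol\chi)$, which vanishes unless $h$ is squarefree and coprime to $q$. In that case the second is $\ol\chi(h)\tau(\ol\chi)\chi(n)c_h(n)$, with $c_h$ the Ramanujan sum. Therefore
\begin{equation}\label{decomp}
D(s;a,c)=\sum_{qr=c}\ \sideset{}{^*}\sum_{\substack{\chi\bmod q\\ \chi(-1)=(-1)^\delta}}\chi(a)\frac{\tau(\ol\chi)^2}{\varphi(q)}\,r^{1-2s}P(s;r,\chi)L(s,\Pi\times\chi),
\end{equation}
where $P$ is defined by
$$
P(s;r,\chi)L(s,\Pi\times\chi)=\sum_{mh=r}\frac{\mu(h)\ol\chi(h)^2}{h^{1-2s}\varphi(h)}\sum_{n\ge1}\frac{A(n,m)\chi(n)c_h(n)}{n^s}.
$$
This is multiplicative in $r$. We compute it for $r=p^b$ with $b\ge1$.

Let $e_1,e_2,e_3$ and $e_4=1$ be the elementary symmetric functions of the Satake parameters at $p$. Put $E(x)=1-e_1x+e_2x^2-e_3x^3+x^4$ and
$$
B_b=s_{(b,b,0,0)},\qquad U_b=s_{(b,b,1,0)},\qquad U_b'=s_{(b,b-1,0,0)},
$$
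with the convention $B_{-1}=U_0=0$. Passing from $\Pi$ to $\wt\Pi$ fixes $B_b$ and $e_2$, exchanges $U_b$ with $U'_b$, and exchanges $e_1$ with $e_3$. Pieri's rule reads $e_1B_b=U'_{b+1}+U_b$.

If $p\mid q$, then $P(s;p^b,\chi)=B_b$.

Suppose now that $p\nmid q$. Put $x=\chi(p)p^{-s}$, $x'=1/(px)$ and $F_b(x)=\sum_{k\ge0}A(p^k,p^b)x^k$. Weyl's character formula extends $a_k=A(p^k,p^b)$ to all $k\in\mathbb Z$. The extended sequence satisfies $\sum_{i=0}^4(-1)^ie_ia_{k-i}=0$, and it has $a_{-1}=0$ and $a_{-2}=-B_{b-1}$. It follows that $EF_b$ has degree at most $2$, and that its coefficient of $x^2$ is $B_{b-1}$. Its coefficient of $x$ is $U'_{b+1}-e_1B_b=-U_b$. Thus
$$
E(x)F_b(x)=B_b-U_bx+B_{b-1}x^2\qquad(b\ge0).
$$
The terms $h=1$ and $h=p$ in the definition of $P$ now give
\begin{align*}
P(s;p^b,\chi)&=E(x)F_b(x)-\frac{E(x)}{px^2}\Big(F_{b-1}(x)-\frac{p}{p-1}B_{b-1}\Big)\\
&=B_b-\frac{B_{b-2}}p-U_bx-U'_bx'+\frac{B_{b-1}}{p-1}\big(e_2-e_3x-e_1x'+px^2+px'^2\big).
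\end{align*}

The substitution $(s,\chi,\Pi)\mapsto(1-s,\ol\chi,\wt\Pi)$ exchanges $x$ and $x'$. Hence $P$ is entire and invariant under this substitution. By \eqref{FE},
$$
\tau(\ol\chi)^2L(s,\Pi\times\chi)=\gamma(s)q^{2-4s}\tau(\chi)^2L(1-s,\wt\Pi\times\ol\chi).
$$
Inserting this in \eqref{decomp} proves \eqref{vor}. The explicit formula also shows that $|P(\frac12;r,\chi)|\le r^{O(1)}$, which gives \eqref{SbyL}.
\end{proof}

\section{Spectral expansion of the moment}\label{expansion}

\subsection{An approximate functional equation}

Put
$$
g_1(z):=e^{z^2}\prod_{j=1}^4\Big(1-\frac{z}{\frac12+\ol{\mu_j}}\Big),\qquad g_2(z):=\gamma(\tfrac12-z)g_1(-z).
$$
The polynomial cancels the first pole of each gamma factor in the numerator of $\gamma(\frac12-z)$, and $|\frac12+\ol{\mu_j}|\ge\frac1{17}$. So both functions are holomorphic on $\Ree z\ge-2$. By Stirling's formula they satisfy
\begin{equation}\label{gbound}
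g_i(z)\preccurlyeq e^{-(\Ima z)^2/2}
\end{equation}
in fixed vertical strips of this half-plane. Note that $g_1(0)=1$ and $g_2(0)=\gamma(\frac12)$. Let
$$
V_i(y):=\frac1{2\pi i}\int_{(2)}g_i(z)y^{-z}\frac{dz}z .
$$
Shifting the contour shows that $y^jV_i^{(j)}(y)\preccurlyeq\min(1,y^{-10})$ for $j\le3$.

We integrate $D(\frac12+z;a,c)c^{2z}g_1(z)/z$ along $\Ree z=2$, move the line to $\Ree z=-2$, and apply \eqref{vor}. The result is
\begin{equation}\label{afe}
\mc S(c;a)=\sum_{mc'=c}\sum_{n\ge1}\frac{A(n,m)S_\delta(an,1;c')V_1(n/c'^2)+\wt A(n,m)S_\delta(\ol an,1;c')V_2(n/c'^2)}{\sqrt n}.
\end{equation}
Estimating every term trivially with \eqref{trivial}, we get
\begin{equation}\label{Striv}
\mc S(c;a)\preccurlyeq c^4.
\end{equation}

\subsection{The weight function}

For $\Ree v=1/8$ the integral $\mc K_\varpi(v):=\kappa^{-2v}\int_0^\infty\mc J_\varpi(x)x^{2v-1}dx$ converges absolutely. In the non-holomorphic case it equals
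\begin{equation}\label{Kmaass}
\mc K_\varpi(v)=\tfrac12(2\pi\kappa)^{-2v}\,\Gamma(v+it)\Gamma(v-it)\big(\cos\pi v+(-1)^\delta\epsilon_\varpi\cosh\pi t\big).
\end{equation}
In the holomorphic case it equals
\begin{equation}\label{Khol}
\mc K_\varpi(v)=\frac{\pi i^k}2(2\pi\kappa)^{-2v}\,\frac{\Gamma(\frac{k-1}2+v)}{\Gamma(\frac{k+1}2-v)}.
\end{equation}
These formulae define $\mc K_\varpi$ on all of $\mathbb C$. Let $v=\sigma+iy$ lie in a fixed strip, at a distance bounded below from the poles of the gamma factors. Then Stirling's formula gives, in the two cases,
\begin{equation}\label{Kbound}
\mc K_\varpi(v)\ll\big((1+|y+t|)(1+|y-t|)\big)^{\sigma-\frac12},\qquad \mc K_\varpi(v)\ll(k+|y|)^{2\sigma-1}.
\end{equation}

For $g\in\{g_1,g_2\}$ and $\Ree u>1/8$, we define
\begin{equation}\label{H}
H_\varpi(u;g):=\frac1{2\pi i}\int_{(1/8)}\frac{g(u-v)}{u-v}\,\mc K_\varpi(v)\,dv .
\end{equation}

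\begin{lem}\label{Hlem}
The function $H_\varpi(u;g)$ extends meromorphically to $-1<\Ree u<5$, where it has the following properties.
\begin{enumerate}
\item[(i)] The difference $H_\varpi(u;g)-g(0)\mc K_\varpi(u)$ is holomorphic and $\preccurlyeq(\|\varpi\|+|u|)^{O(1)}$.
\item[(ii)] Let $B\ge2$ be a fixed integer. If $\|\varpi\|\ge2|\Ima u|+2B+5$, then $H_\varpi(u;g)$ is holomorphic at $u$ and $\preccurlyeq\|\varpi\|^{-B}$.
\end{enumerate}
\end{lem}

\begin{proof}
Moving the contour in \eqref{H} to the right, past $v=u$, we obtain
$$
H_\varpi(u;g)=g(0)\mc K_\varpi(u)+\frac1{2\pi i}\int_{(-3/2)}g(z)\mc K_\varpi(u-z)\frac{dz}z.
$$
For $\Ree u>-1$ we have $\Ree(u-z)>1/2$ on this contour. So (i) follows from \eqref{gbound} and \eqref{Kbound}.

For (ii) we move the contour in \eqref{H} to $\Ree v=-B-\frac12$ instead. The new integral is holomorphic for $-1<\Ree u<5$, and it is $\preccurlyeq\|\varpi\|^{-B}$ by \eqref{gbound} and \eqref{Kbound}. In the holomorphic case no pole is crossed. In the other case $t$ is real and we cross the poles $v=\pm it-l$, for $0\le l\le B$. Their contribution is
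$$
\sum_{\pm}\sum_{l=0}^B\frac{g(u\mp it+l)}{u\mp it+l}\operatorname*{Res}_{v=\pm it-l}\mc K_\varpi(v).
$$
Since $|\Ima(u\mp it)|\ge|t|/2$, this is holomorphic at $u$ and $\preccurlyeq|t|^{O(1)}e^{-t^2/8}$.
\end{proof}

\subsection{The reciprocity formula}

Define the $\GL(4)\times\GL(2)$ moment
$$
\mc M_{M,b}(u;\Pi,g):=\int\mc L_\varpi(\tfrac12+u,\Pi)\,H_\varpi(u;g)\,d\varpi .
$$
From now on $B$ is a sufficiently large absolute constant. By (K1), Lemma \ref{Lvarpi} and Lemma \ref{Hlem}(ii), the following holds for $-1<\Ree u<5$:
\begin{equation}\label{tail}
\int_{\|\varpi\|\ge2|\Ima u|+2B+5}\big|\mc L_\varpi(\tfrac12+u,\Pi)H_\varpi(u;g)\big|\,d\varpi\preccurlyeq1,
\end{equation}
and the convergence is locally uniform.

Besides $Z(u)$, we consider the series
$$
Z^\sharp(u):=\sum_{(c,3)=1}\frac{\mc S(c;27)}{c^{1+2u}}.
$$
By \eqref{Striv}, both series converge absolutely for $\Ree u>2$.

\begin{prop}\label{reciprocity}
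For $3<\Ree u<5$ we have
\begin{align}
Z(u)&=\mc M_{1,1}(u;\Pi,g_1)+\mc M_{1,1}(u;\wt\Pi,g_2),\label{rec1}\\
Z^\sharp(u)&=\mc M_{3,81}(u;\Pi,g_1)+\mc M_{27,1}(u;\wt\Pi,g_2).\label{rec2}
\end{align}
\end{prop}

\begin{proof}
We insert \eqref{afe}. The resulting multiple series converges absolutely, by the estimate that gave \eqref{Striv}. The first half of \eqref{afe} contributes
$$
\sum_{n,m}\frac{A(n,m)}{(nm^2)^{\frac12+u}}\sum_{c'}\frac{S_\delta(an,1;c')}{c'}\Big(\frac n{c'^2}\Big)^{u}V_1\Big(\frac n{c'^2}\Big).
$$
For $Z$ we have $a=1$. For $Z^\sharp$ we have $a=27$ and the restriction $(mc',3)=1$. The second half has the same shape, with $\wt A$, $\ol a$ and $V_2$. Moreover
$$
S_\delta(27n,1;c')=S_\delta(\ol3n,81;c')\qquad\text{for }(c',3)=1.
$$
So each of the four inner sums is the left-hand side of \eqref{Kuz}, for the pair $(M,b)$ shown in \eqref{rec1} or \eqref{rec2} and for $\phi(x)=(x/\kappa)^{2u}V_i(x^2/\kappa^2)$.

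We write $V_i$ as an integral over the line $\Ree z=\Ree u-\frac18$ and apply Fubini's theorem. This gives $\int_0^\infty\mc J_\varpi(x)\phi(x)\,dx/x=H_\varpi(u;g_i)$. By \eqref{trivial}, (K1) and Lemma \ref{Hlem}, we may then sum over $n$ and $m$ under the spectral integral.
\end{proof}

The reason for the choice $a=27$ is the asymmetry in \eqref{rec2}. The form $f$ occurs in the second moment and not in the first, so its contribution cannot cancel between the two.

\section{Analytic continuation}\label{continuation}

\begin{prop}\label{cont}
There are a connected open set $\Omega\subset\mathbb C$ and a circle $\Gamma\subset\Omega$ centred at $-1/2$, both independent of $\Pi$, with the following properties.
\begin{enumerate}
\item[(i)] The set $\Omega$ contains the disc $\Delta=\{|u-4|\le\frac12\}$. The function $Z^\sharp$ extends holomorphically to $\Omega$, and $Z^\sharp(u)\preccurlyeq1$ on every fixed compact subset of $\Omega$.
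\item[(ii)] For an absolute constant $c_0\ne0$, we have
$$
\frac1{2\pi i}\int_\Gamma Z^\sharp(u)\,du-c_0\,\gamma(\tfrac12)L(0,\wt\Pi\times f)\preccurlyeq|L(\tfrac12,\Pi\times\psi_\delta)|.
$$
\end{enumerate}
\end{prop}

\begin{proof}
We work in the rectangle $\mc R=\{-1<\Ree u<5,\ |\Ima u|<1\}$, and we put $T=2B+7$. By \eqref{tail}, Lemma \ref{Lvarpi} and Lemma \ref{Hlem}(i), each moment in \eqref{rec2} is the sum of a function that is holomorphic and $\preccurlyeq1$ on $\mc R$, and of
\begin{equation}\label{polar}
g(0)\int_{\|\varpi\|\le T}\mc L_\varpi(\tfrac12+u,\Pi')\,\mc K_\varpi(u)\,d\varpi ,
\end{equation}
where $(\Pi',g)$ is $(\Pi,g_1)$ or $(\wt\Pi,g_2)$.

\emph{The cuspidal part.} The cusp forms contribute a finite sum to \eqref{polar}. It is meromorphic on $\mc R$, and its poles lie in a finite set independent of $\Pi$. It is $\preccurlyeq1$ on compact sets avoiding that finite set.

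By \eqref{Kmaass}, a Maass form can only produce poles whose real part is within $7/64$ of an integer. By \eqref{Khol}, a holomorphic form produces a pole in $\mc R$ only if $k=2$, and the pole is then at $u=-1/2$. So the only cusp form contributing a pole at $-1/2$ is $f$, in the second moment of \eqref{rec2}. By Lemma \ref{Lvarpi}, its residue is
$$
c_0\,\gamma(\tfrac12)L(0,\wt\Pi\times f),\qquad c_0=-\pi^2\xi/\sqrt{27}.
$$

\emph{The Eisenstein part.} Fix an Eisenstein family, with character $\psi$. Up to a bounded constant, its contribution to \eqref{polar} is
\begin{equation}\label{Eis}
I(u)=\int_{1-T}^{T-1}L(\tfrac12+u+it,\Pi'\times\psi)L(\tfrac12+u-it,\Pi'\times\psi)\,\Xi(u,t)\,\mc K_\varpi(u)\,dt .
\end{equation}
Here $\Xi(u,t)=\sum_d\xi_{\varpi,d}R_d(3^{-1/2-u})$. By (K2), this function is entire in $u$ and meromorphic in $t$. Its poles lie in a discrete set of non-real values of $t$ which is independent of $\Pi$, and it is $O(1)$ on compact sets avoiding them. The integral \eqref{Eis} is holomorphic for $\Ree u>0$.

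Choose $0<\rho<1/10$ so that $\Xi$ has no pole with $|t\pm\frac12|\le2\rho$, and let $\mc U=\{|u-\frac i2|<\rho\}$. For $u\in\mc U$, the only poles of $\mc K_\varpi(u)$ with $|\Ima t|\le2\rho$ are $t=-iu$ and $t=iu$. They are within distance $\rho$ of $\frac12$ and $-\frac12$ respectively. When $\Ree u>0$, the first lies below the real axis and the second above it.

We deform the path in \eqref{Eis} along semicircles of radius $2\rho$, passing above $\frac12$ and below $-\frac12$. This continues $I$ holomorphically to $\mc U$. For $u\in\mc U$ with $\Ree u<0$ we move the path back to the real axis. The continuation is then equal to the integral \eqref{Eis} plus the contribution of the two poles, which is
\begin{multline}\label{resid}
\pi\big(1+(-1)^\delta\psi(-1)\big)(2\pi\kappa)^{-2u}\,\Gamma(2u)\cos(\pi u)\big(\Xi(u,iu)+\Xi(u,-iu)\big)\\
\times L(\tfrac12+2u,\Pi'\times\psi)\,L(\tfrac12,\Pi'\times\psi).
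\end{multline}
The integral \eqref{Eis} is holomorphic for $-1<\Ree u<0$. The expression \eqref{resid} is meromorphic on $\mathbb C$, with poles in a discrete set independent of $\Pi$. All of these expressions are $\preccurlyeq1$ on fixed compact subsets of their domains that avoid this set.

Now \eqref{resid} vanishes unless $\psi=\psi_\delta$. Since $\psi_\delta$ is real, we have $|L(\frac12,\wt\Pi\times\psi_\delta)|=|L(\frac12,\Pi\times\psi_\delta)|$. On the same compact sets, \eqref{resid} is therefore $\preccurlyeq|L(\frac12,\Pi\times\psi_\delta)|$.

\emph{Choice of $\Omega$ and $\Gamma$.} Let $\mc P$ be the finite set of all possible poles in $\mc R$ met above, and put
$$
\Omega=\big((\mc R\setminus i\mathbb R)\cup\mc U\big)\setminus\mc P.
$$
This set is open and connected, and (i) holds. Take $\Gamma$ small enough that its closed interior lies in the left half of $\mc R$ and meets $\mc P$ only at $-1/2$. Then only $f$ and the terms \eqref{resid} contribute to the integral over $\Gamma$. This proves (ii).
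\end{proof}

\section{Conclusion}\label{conclusion}

\subsection{Proof of Theorem \ref{moment}}

For $M=1$ all spectral parameters are real, so $\mc K_\varpi(u)$ is holomorphic for $\Ree u>0$. By \eqref{tail}, \eqref{Kbound} and Lemmas \ref{Lvarpi} and \ref{Hlem}, the right-hand side of \eqref{rec1} is holomorphic for $0<\Ree u<5$. The same results give
$$
Z(u)\ll_\epsilon C^{O(1)}(1+|u|)^{O(1)}\qquad(\epsilon/2\le\Ree u\le4).
$$
Let $\widehat W$ be the Mellin transform of $W$. The left-hand side of \eqref{sqrt} equals
$$
\frac1{\pi i}\int_{(4)}Z(u)\,\widehat W(1+2u)\,Q^{1+2u}\,du.
$$
Moving the line to $\Ree u=\epsilon/2$ proves \eqref{sqrt}.

Now let $u=\sigma+it$, with $t\ne0$ fixed and $\sigma\to0^+$. By Lemma \ref{Hlem} and \eqref{Kmaass}, the Eisenstein part of \eqref{rec1} grows at most like $\log(1/\sigma)$. The cusp forms of spectral parameter other than $|t|$ contribute a bounded amount, and so do the holomorphic forms. For a Maass cusp form of spectral parameter $|t|$, we have
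$$
\lim_{\sigma\to0^+}\sigma H_\varpi(\sigma+it;g)=g(0)\,\frac{\Gamma(2it)\cosh(\pi t)}{(2\pi)^{2it}}\cdot\frac{1+(-1)^\delta\epsilon_\varpi}2 .
$$
Together with (K3), this gives the stated limit. \qed

\subsection{Proof of Theorem \ref{least}}

Let $X\ge3$, and let $A_1$ be as in \eqref{SbyL}. Suppose that
\begin{equation}\label{small}
|L(\tfrac12,\Pi\times\chi)|\le X^{-A_1-1}
\end{equation}
for every primitive $\chi$ of conductor at most $X$ with $\chi(-1)=(-1)^\delta$. We shall show that $X\preccurlyeq1$.

We use \eqref{SbyL} for $c\le X$ and \eqref{Striv} for $c>X$. Since $\Ree(1+2u)\ge8$ on $\Delta$, we obtain
$$
\sup_\Delta|Z^\sharp|\preccurlyeq X^{-1}.
$$

Next we apply Hadamard's three-circles theorem along finitely many chains of discs in $\Omega$ leading from $\Delta$ to $\Gamma$. This yields a number $\theta\in(0,1)$ and a compact set $\Omega'\subset\Omega$ such that
$$
\sup_\Gamma|F|\le\big(\sup_\Delta|F|\big)^{\theta}\big(\sup_{\Omega'}|F|\big)^{1-\theta}
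$$
for every holomorphic function $F$ on $\Omega$. Neither $\theta$ nor $\Omega'$ depends on $\Pi$. Taking $F=Z^\sharp$ and using Proposition \ref{cont}(i), we find
$$
\sup_\Gamma|Z^\sharp|\preccurlyeq X^{-\theta}.
$$

The hypothesis \eqref{small} applies in particular to $\chi=\psi_\delta$. Since $|\gamma(\frac12)|=1$, Proposition \ref{cont}(ii) gives
$$
L(0,\wt\Pi\times f)\preccurlyeq X^{-\theta}.
$$
Comparing with Lemma \ref{edge}, we conclude that $X\le C^{A_2}$ for an absolute constant $A_2>0$. Hence \eqref{small} fails for some $\chi$ when $X=C^{A_2+1}$. The theorem follows with $A=(A_1+1)(A_2+1)$. \qed

\subsection{Proof of Corollary \ref{cor}}

The representations $\operatorname{Sym}^3\pi_1$ and $\pi_1\boxtimes\pi_2$ are automorphic, by \cite{KS} and \cite{Ra}. They are unramified at the finite places and have trivial central character. They are also cuspidal, because forms of level one are neither dihedral nor tetrahedral, and distinct ones are not twists of each other. Their analytic conductors are $T^{O(1)}$.

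Let $k_i\ge12$ be the weight of $\pi_i$ when it is holomorphic. The only weights that can occur at infinity are $k_1$, $k_2$, $3k_1-2$ and the odd numbers $k_1+k_2-1$ and $|k_1-k_2|+1$. None of them equals $2$, so Theorem \ref{least} applies. \qed

\end{document}
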